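# Optimal boundary Harnack inequalities for the fractional $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the optimal Hölder exponent in the boundary Harnack inequality for the fractional $p$-Laplacian in $C^{1,1}$ domains, for all $0<s<1$ and $1<p<\infty$. The exponent $\alpha_*(s,p)\in(0,1]$ does not depend on the dimension and is determined by an explicit meromorphic function. If $u$ and $v$ are positive fractional $p$-harmonic functions vanishing on a common exterior patch, then $u^{1/s}\in C^{1,\alpha}$ and $u/d^s,\ u/v\in C^\alpha$ up to the boundary for every $\alpha<\alpha_*$. For $\alpha_*<\alpha<1$ this fails already in a half-space. In particular, the smoothness of quotients known for $p=2$ does not extend to the nonlinear equation. We have $s<\alpha_*<1$ whenever $1<p<2$, and $\alpha_*\sim\pi^4s/(3\log^3p)$ as $p\to\infty$. The decay in $p$ is caused by modes that oscillate logarithmically at the boundary.

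## 1. Introduction and statement of main results

The quotient of two positive harmonic functions that vanish on a smooth boundary portion is smooth up to that portion. By a theorem of Grubb [Gr], the same holds for the fractional Laplacian. For the fractional $p$-Laplacian, quotients are known to be Hölder continuous with some small, unidentified exponent [IMS20, IM24, N]. The purpose of this paper is to identify the exponent.

Let $n\ge1$, $0<s<1$ and $1<p<\infty$. Put $J_p(a)=|a|^{p-2}a$ and $K(y)=|y|^{-n-sp}$, and let
$$\mathcal Fu(x)=\mathrm{PV}\!\int_{\mathbb R^n}J_p(u(x)-u(y))K(x-y)\,dy .$$
Our results are local, so we take
$$\Omega=\{x_n>\gamma(x')\},\qquad \gamma(0)=0,\qquad \|\nabla\gamma\|_{C^{0,1}}\le M .$$
We write $d(x)=\operatorname{dist}(x,\Omega^c)$ and $\mathbb H=\{x_n>0\}$.

Let $B$ be a ball and let $f$ be bounded and continuous. A *positive solution in $\Omega\cap B$ with right side $f$* is a function $u\ge0$ on $\mathbb R^n$ such that

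- $u\in C(B)\cap W^{s,p}_{\rm loc}(\Omega\cap B)$ and $\int u^{p-1}(1+|y|)^{-n-sp}dy<\infty$;
- $u>0$ in $\Omega\cap B$ and $u=0$ in $B\setminus\Omega$;
- $\mathcal Fu=f$ weakly in $\Omega\cap B$.

For $-1-s<\operatorname{Re}\zeta<s$ define the *boundary symbol*
$$\Phi(\zeta)=\int_0^1(\tau^{-\zeta}-1)(1-\tau^{1+\zeta})\,\frac{\tau^{s-1}(1-\tau^s)^{p-2}}{(1-\tau)^{1+sp}}\,d\tau .\tag{1.1}$$
It extends meromorphically to $\mathbb C$. Set $p^\sharp=\infty$ if $p$ is an even integer and $p^\sharp=p$ otherwise, and define
$$\bar\alpha=\min\{1,sp^\sharp\},\qquad
\alpha_*(s,p)=\sup\{\alpha\le\bar\alpha:\ \Phi\text{ has no zero with }0<\operatorname{Re}\zeta<\alpha\}.\tag{1.2}$$

Our main results are the following three theorems.

**Theorem 1.1.** *Let $0<\alpha<\alpha_*$, and let $u,v$ be positive solutions in $\Omega\cap B_1$ with right side zero. Then, for some $r_0>0$,*
$$u^{1/s}\in C^{1,\alpha}(\overline\Omega\cap B_{r_0}),\qquad \frac u{d^s},\ \frac uv\in C^\alpha(\overline\Omega\cap B_{r_0}).$$

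**Theorem 1.2.** *Let $\alpha_*<\alpha<1$. There is a positive solution $u=u(x_n)$ in $\mathbb H\cap B_1$, with right side zero, for which no constant $q$ satisfies $u/x_n^s=q+O(x_n^\alpha)$ as $x_n\downarrow0$.*

Since $(x_n)_+^s$ is also a solution, Theorem 1.1 is sharp for $u/v$ as well as for $u/d^s$.

**Theorem 1.3.** *We always have $\alpha_*>0$. Moreover:*

1. *$\alpha_*(s,2)=1$.*
2. *If $1<p<2$, then $\Phi$ has exactly one zero $\zeta_1$ in $(s,2s)$, and $\alpha_*=\min\{sp,\zeta_1\}\in(s,1)$.*
3. *For fixed $s$,*
$$\lim_{p\to\infty}\ \alpha_*(s,p)\,(\log p)^3=\frac{\pi^4s}{3},$$
*and for large $p$ the zeros that determine $\alpha_*$ are not real.*

Theorem 1.1 follows from a quantitative statement that allows a right side.

**Theorem 1.4.** *Let $0<\alpha<\alpha_*$. Let $u$ be a positive solution in $\Omega\cap B_1$ with right side $f$, and assume that*
$$M^{-1}d^s\le u\le Md^s\ \text{ in }\Omega\cap B_1,\qquad \int_{|y|>1}u^{p-1}K\,dy\le M.\tag{1.3}$$

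1. *If $\|f\|_{C^{(\alpha-s)_+}}\le M$, then $u/d^s$ has a limit $q(z)$ at each $z\in\partial\Omega\cap B_{1/2}$, and*
$$|u(x)/d(x)^s-q(z)|\le C|x-z|^\alpha\qquad(x\in\Omega\cap B_{1/2}).$$
2. *If $\|f\|_{C^{m+1}}\le M$, where $m=\lceil p\rceil$, then $\|u^{1/s}\|_{C^{1,\alpha}(\overline\Omega\cap B_{r_0})}\le C$.*

*The constants $C$ and $r_0$ depend only on $n,s,p,\alpha,M$.*

**Remark 1.5.** When $f\ge0$, condition (1.3) holds in a smaller ball for some $M$; see Lemma 2.4. For $\alpha\le s$, part 1 uses only a bound on $|f|$.

**Remark 1.6.** Quotients need not be Lipschitz in a half-space if $p<2$, if $p$ is large, or if $sp<1$ and $p$ is not an even integer. For large $p$, even the exponent $s$, which holds in the linear theory with bounded right sides, is false for fractional $p$-harmonic functions.

### 1.1. Relation to the literature

For $p=2$, Ros-Oton and Serra [RS14, RS16] proved Hölder estimates for $u/d^s$. Grubb [Gr] and Abatangelo and Ros-Oton [AR] proved regularity of every order.

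For $p\ne2$, Iannizzotto, Mosconi and Squassina proved the bound $|u|\le Cd^s$ in [IMS16], and Hölder continuity of $u/d^s$ for $p\geq2$ in [IMS20]. Iannizzotto and Mosconi [IM24] treated $p<2$. These results allow sign-changing solutions, which we do not consider. They do not determine the exponent, as is also pointed out in [IM26].

Our starting point is the paper of Nyström [N]. It proves Hölder continuity of quotients, with a small exponent, in Reifenberg flat domains for $2\le p<2/(1-s)$. It also analyses the equation linearized at $(x_n)_+^s$. We work in smoother domains, so Theorem 1.1 does not contain the main theorem of [N]. In our domains it gives the sharp exponent, and it gives the estimate $|\nabla u|\asymp u/d$ of [N] near the boundary for all $s$ and $p$. The restriction on $p$ in [N] comes from the interior gradient estimate of [GJS], which we do not use.

We borrow several methods. Linearization of flat solutions by compactness goes back to Savin [Sa] and De Silva [DS]; for linear nonlocal operators see [RS16, RW]. Half-relaxed limits and doubling of variables are taken from [CIL]. Equations that hold up to a polynomial appear in [DSV]. Reading boundary exponents from a Mellin symbol is the method of Kondrat'ev [Ko].

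### 1.2. Convention on constants

Unless otherwise stated, $c$ and $C$ depend at most on $n,s,p,\alpha,M$. We write $X\asymp Y$ if $cY\le X\le CY$. A power with exponent $-\infty$ of a number larger than one is zero, and so is a power with exponent $+\infty$ of a number smaller than one.

### 1.3. Outline of the proof

We work with $U=u^{1/s}$, for which the half-space solutions are positive parts of affine functions. The nonlinearity becomes a monotone function of $U(y)$. Its total variation controls all linearization errors, in the singular and degenerate ranges alike.

If $U=(x_n+\varepsilon w)_+$, then $w$ solves a linear equation in $\mathbb H$ in the limit $\varepsilon\to0$. This equation has interior order $2-p(1-s)$, which may be negative, so we do not rely on a Harnack inequality for compactness. Instead, the upper and lower limits of $w$ satisfy inequalities with the same nonlocal term, and this forces them to agree.

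When $\alpha\geq s$, the limit grows too fast for the equation to make sense. We therefore subtract a Taylor polynomial in $u(x)$. The finite smoothness of $J_p$ allows this exactly for $\alpha<sp^\sharp$. A Liouville theorem then shows that the limits are combinations of the modes $x_n^{1+\zeta}$ with $\Phi(\zeta)=0$, possibly with logarithmic factors.

### 1.4. Organization of the paper

Section 2 contains the basic estimates. Section 3 proves Theorem 1.3, and Section 4 the Liouville theorem. Sections 5 and 6 prove Theorems 1.4 and 1.1, and Section 7 proves Theorem 1.2. Section 8 lists what remains open.

## 2. Basic estimates

### 2.1. The nonlinearity

We always write $U=u^{1/s}$. For $t\ge0$ put
$$\Theta_t(\tau)=J_p(\tau_+^s-t^s).$$
This is a continuous nondecreasing function with $|\Theta_t(\tau)|\le|\tau-t|^{s(p-1)}$, and
$$\mathcal Fu(x)=-\mathrm{PV}\!\int\Theta_{U(x)}(U(y))K(x-y)\,dy.$$
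The half-space profile solves the equation ([IMS16], [N, Proposition 4.1]). Thus, if $\ell$ is affine and $\ell(x)=t>0$, then
$$\mathrm{PV}\!\int\Theta_t(\ell(y))K(x-y)\,dy=0.\tag{2.1}$$

**Lemma 2.1.** *Let $\Xi$ be continuous and of locally bounded variation. Let $\ell$ be affine with $|\nabla\ell|\asymp1$, and let $|g|\le a$ in $B_r(x)$. Then*
$$\int_{B_r(x)}|\Xi(\ell+g)-\Xi(\ell)|\,dy\le Ca\,r^{n-1}\operatorname{Var}\Xi,$$
*where the variation is taken over the $a$-neighborhood of $\ell(B_r(x))$. In particular, if $|\ell(x)-t|+a\le Cr$, then*
$$\int_{r/2<|y-x|<r}|\Theta_t(\ell+g)-\Theta_t(\ell)|K(x-y)\,dy\le Ca\,r^{-1-s}.\tag{2.2}$$

*Proof.* The integrand is at most $\int\mathbf 1_{\{|\tau-\ell(y)|\le a\}}\,|d\Xi|(\tau)$. Each slab $\{|\ell-\tau|\le a\}$ meets $B_r(x)$ in measure at most $Car^{n-1}$. ∎

**Lemma 2.2.** *Let $\Xi_j$ be continuous monotone functions converging to $\Xi$ locally uniformly, and in $C^1_{\rm loc}$ off a finite set. Let $\ell_j\to y_n$ be affine, let $\varepsilon_j\to0$, and let $g_j\to g$ weakly-$*$ in $L^\infty_{\rm loc}$. Then*
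$$\varepsilon_j^{-1}\big[\Xi_j(\ell_j+\varepsilon_jg_j)-\Xi_j(\ell_j)\big]\to\Xi'(y_n)\,g\quad\text{weakly in }L^1_{\rm loc}.$$

*Proof.* Outside thin slabs around the exceptional values of $y_n$, this follows from the $C^1$ convergence. By the proof of Lemma 2.1, the $L^1$ norm over the slabs is bounded by the oscillation of $\Xi_j$ over short intervals. That oscillation is uniformly small. ∎

Let $N$ be the largest integer smaller than $p-1$, and write
$$J_p(a-\theta)=\sum_{i=0}^N\frac{(-\theta)^i}{i!}J_p^{(i)}(a)+\mathcal R_\theta(a).\tag{2.3}$$
For $\theta\ne0$ we have $\mathcal R_\theta(a)=|\theta|^{p-1}\mathcal R_{\pm1}(a/|\theta|)$. If $p$ is not an integer, then $\mathcal R_{\pm1}'(a)=O(|a|^{p-3-N})$ at infinity, which is integrable. If $p$ is an integer, then $\mathcal R_{\pm1}$ is constant near $+\infty$ and near $-\infty$. Hence
$$\operatorname{Var}_{\mathbb R}\mathcal R_\theta\le C|\theta|^{p-1},\qquad \operatorname{Var}_{\mathbb R}\mathcal R_\theta=0\ \text{ if $p$ is even}.\tag{2.4}$$

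Taking $a=\tau_+^s$ and $\theta=t^s$ in (2.3) gives a splitting $\Theta_t=\Theta_t^\sharp+\Theta_t^\flat$, where $\Theta^\flat_t(\tau)=\mathcal R_{t^s}(\tau_+^s)$. As a function of $t$, $\Theta_t^\sharp(\tau)$ belongs to
$$\mathcal P=\operatorname{span}\{t^{is}:0\le i\le N\}.$$

### 2.2. Contact points

An affine function $\ell$ *touches $Z$ from above at $x$* if $\ell(x)=Z(x)$ and $Z\le\ell+C|\cdot-x|^2$ near $x$ for some $C$. Touching from below is defined symmetrically.

**Lemma 2.3.** *Let $u$ be a positive solution with right side $f$, let $x\in\Omega\cap B$, and put $t=U(x)$. If a nonconstant affine function $\ell$ touches $U$ from above at $x$, then*
$$f(x)+\int[\Theta_t(U)-\Theta_t(\ell)]K(x-y)\,dy\ge0 .$$
*The reverse inequality holds for contact from below.*

*Proof.* Continuous weak solutions are viscosity solutions; see [KKL, Theorem 1.2], and [BM] for a right side. This means the following. Suppose a $C^2$ function $\phi$ with $\nabla\phi(x)\neq0$ touches $u$ from above at $x$. Then the function equal to $\phi$ in a small ball about $x$, and to $u$ elsewhere, satisfies $\mathcal F\le f$ at $x$.

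Apply this with $\phi=(\ell+C|\cdot-x|^2)^s$, subtract (2.1), and shrink the ball. By (2.2), the positive part of the integrand is integrable near $x$. ∎

### 2.3. Two-sided bounds and a first approximation

Near any boundary point in $B_{3/4}$, a rigid motion and a fixed dilation reduce matters to
$$\gamma(0)=0,\qquad\nabla\gamma(0)=0,\qquad|D^2\gamma|\le1.\tag{2.5}$$
We then put $h=x_n-\gamma(x')$, so that $h\asymp d$ in $\Omega\cap B_1$.

**Lemma 2.4.** *If $u$ is a positive solution in $\Omega\cap B_1$ with right side $f\ge0$, then $u\asymp d^s$ in $\Omega\cap B_{1/2}$, with constants depending on $u$.*

*Proof.* It suffices to assume (2.5) and to bound $U$ on the normal ray from the origin. The constants will depend only on bounds for $u$, $f$ and the tail, and on a lower bound for $u$ away from $\partial\Omega$.

*Upper bound.* Let $V=\delta U$, with $\delta$ so small that $V\le r$ in $B_{1/2}$, and let $\psi=h+|x'|^2$. Suppose that $V-\psi$ has a positive maximum $\mu$ over $\overline\Omega\cap\overline B_{1/2}$, attained at $x$. Then $x\in\Omega$ and $\psi(x)<r$. For small $r$ the point $x$ is close to $0$, and $\psi\ge2r$ on $B_r(x+4re_n)$.

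Apply Lemma 2.3 with the tangent plane of $\psi+\mu$. By (2.2), replacing $V$ by $\psi+\mu$ in $B_{1/2}$ gives a bounded integral. On $B_r(x+4re_n)$ this replacement increases the integral by at least $cr^{-s}$. Thus $0\le C-cr^{-s}$, which is false for small $r$. Hence $V\le\psi$.

*Lower bound.* Let $V=U/\delta$ and $\psi=h-|x'|^2$. For small $\delta$, a positive maximum of $\psi-V$ over $\overline B_{1/2}$ can occur only where $|x'|^2<h<1/32$, hence in $\Omega\cap B_{1/4}$. Since $V\ge c/\delta$ on a fixed ball, Lemma 2.3 and (2.2) give $0\ge c\delta^{-s(p-1)}-C$. Thus $V\ge\psi$ for small $\delta$. ∎

**Lemma 2.5.** *Assume (1.3), (2.5) and $|f|\le M$. Then $\operatorname{osc}_{\Omega\cap B_r}(U/h)\to0$ as $r\to0$, uniformly in $u$, $f$ and $\Omega$.*

*Proof.* Let $b_-$ and $b_+$ be the infimum and supremum of $U/h$ in $\Omega\cap B_R$, and suppose that $b_+-b_-\ge\eta$. Let $r=\theta R$ and $G=B_r(3re_n)$. Assume first that $U\ge(b_-+\eta/2)h$ on half of $G$.

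Take $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and put $\psi=b_-h\,(1+\delta\chi(x/r))$. If $\psi-U$ has a positive maximum $\mu$ in $B_R$, it is attained at some $x\in\Omega\cap B_r$. The tangent plane $\ell$ of $\psi-\mu$ at $x$ satisfies
$$|\psi-\mu-\ell|\le C|y-x|^2+C\delta\min\{|y-x|^2/r,\ |y-x|\}.$$
Lemma 2.3, (2.2) and (1.3) therefore give
$$0\ge c(\eta)r^{-s}-C\delta r^{-s}-CR^{-s}.$$
The first term comes from $G$. The last accounts for $f$, the curvature and the complement of $B_R$.

This inequality is false if $\delta$ and $\theta$ are small in terms of $\eta$. Hence $U/h\ge b_-(1+\delta)$ in $\Omega\cap B_{r/2}$. In the other case we use $b_+h(1-\delta\chi(x/r))$ and maximize over $\overline\Omega\cap B_R$. After boundedly many steps the oscillation is below $\eta$. ∎

## 3. The boundary symbol

Put
$$\omega(\vartheta)=e^{-s\vartheta}(1-e^{-s\vartheta})^{p-2}(1-e^{-\vartheta})^{-1-sp}.$$
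Then $\vartheta^2\omega$ is integrable at zero, and
$$\Phi(\zeta)=\int_0^\infty\big(e^{\zeta\vartheta}+e^{-(1+\zeta)\vartheta}-1-e^{-\vartheta}\big)\,\omega(\vartheta)\,d\vartheta.\tag{3.1}$$
The binomial series expands $\omega$ in the exponentials $e^{-((i+1)s+l)\vartheta}$, $i,l\ge0$. This gives the meromorphic continuation of $\Phi$.

Let $\Lambda=1+s$ if $p$ is an integer, and $\Lambda=\min\{1+s,(N+2)s\}$ otherwise. Then $\Lambda\ge\bar\alpha$ and $\Lambda>s$. As $\vartheta\to\infty$,
$$\omega(\vartheta)=\sum_{i=0}^Nb_ie^{-(i+1)s\vartheta}+O(e^{-\Lambda\vartheta}),\qquad b_i=(-1)^i\binom{p-2}{i}\ne0,\tag{3.2}$$
and this expansion may be differentiated.

**Lemma 3.1.** *In the strip $-1-s<\operatorname{Re}\zeta<\Lambda$, the function*
$$\Psi(\zeta)=\Phi(\zeta)\prod_{i=0}^N(\zeta-(i+1)s)$$
*is holomorphic and has the same zeros as $\Phi$. In each closed substrip, $\operatorname{Re}\Phi\le-c$ for large $|\operatorname{Im}\zeta|$. The only zeros with $-1\le\operatorname{Re}\zeta\le0$ are $0$ and $-1$, and they are simple.*

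*Proof.* By (3.2), the poles of $\Phi$ in the strip are exactly the points $(i+1)s$, $i\le N$, that lie in it. They are simple.

Split (3.1) at a small number $\delta$. The real part of the integral over $(0,\delta)$ is at most $C\int_0^\delta\vartheta^2\omega$. On $(\delta,\infty)$, the continued integrals of the two exponentials tend to zero as $|\operatorname{Im}\zeta|\to\infty$, by (3.2) and the Riemann–Lebesgue lemma. The remaining term is at most $-\int_1^\infty\omega$. This proves the second assertion.

Finally, $\operatorname{Re}\Phi(x+iy)<\Phi(x)\le0$ for $-1\le x\le0$ and $y\ne0$. Also $\Phi<0$ on $(-1,0)$, $\Phi'(0)>0$, and $\Phi(-1-\zeta)=\Phi(\zeta)$. ∎

*Proof of Theorem 1.3.* By Lemma 3.1, each closed substrip contains finitely many zeros. Hence $\alpha_*>0$.

*The range $p\le2$.* Here $\omega=\sum c_\mu e^{-\mu\vartheta}$ with all $c_\mu>0$. The two smallest exponents are $s$ and $2s$ if $p<2$, and $s$ and $1+s$ if $p=2$. With $\eta=\zeta(1+\zeta)$, termwise integration gives
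$$\Phi(\zeta)=\eta\sum_\mu\frac{c_\mu(2\mu+1)}{\mu(\mu+1)\,(\mu(\mu+1)-\eta)}.$$
The imaginary part of the sum has the sign of $\operatorname{Im}\eta$. So all zeros with $\operatorname{Re}\zeta>0$ are real. The sum is positive for $0<\zeta<s$, and it increases from $-\infty$ to $+\infty$ between consecutive poles. Thus the first positive zero $\zeta_1$ is the unique zero between the first two poles.

Put $Y(\tau)=(1-\tau^s)/(1-\tau)^s$, which decreases strictly from $1$ to $0$. Put also $V(\tau)=\tau^{s-1}(1-\tau)^{2-2s}$. At $\zeta=1$ the integrand in (1.1) equals $-V'Y^{p-2}/(1-s)$. If $s>1/2$ or $p=2$, the continuation is obtained by subtracting the leading singularity. Integrating by parts,
$$\Phi(1)=\lim_{\delta\to0}\frac{1}{1-s}\Big(-\int_\delta^1V'Y^{p-2}\,d\tau-\delta^{s-1}\Big)=\frac1{1-s}\int_0^1V\,(Y^{p-2})'\,d\tau .$$
For $p=2$ this vanishes, so $\zeta_1=1$. For $p<2$ and $s>1/2$ it is positive, so $\zeta_1<1$. For $p<2$ and $s\le1/2$ we have $sp<1$. Parts 1 and 2 follow.

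*Large $p$.* Put $L=\log p$ and substitute $v=p\tau^s$ in (1.1). For $|\operatorname{Re}\xi|\le1/2$,
$$sp\,\Phi(s\xi)=\int_0^p\big(p^\xi v^{-\xi}-1+O(\tau^{1/2})\big)\,Y^{p-2}(1-\tau)^{-1-2s}\,dv .$$
We have $Y\le e^{-c\tau^s}$ and $Y\le C(1-\tau)^{1-s}$. Hence the weight $Y^{p-2}(1-\tau)^{-1-2s}$ is at most $Ce^{-cv}$ for large $p$. For $v\le L^2$ it equals $e^{-v}(1+O(p^{-\kappa}))$, with some $\kappa=\kappa(s)>0$. Therefore, for each fixed $A$,
$$sp\,\Phi(s\xi)=p^\xi\,\Gamma(1-\xi)-1+O(p^{-\kappa})\quad\text{uniformly for }|\operatorname{Re}\xi|\le A/L.\tag{3.3}$$

In the variable $L\xi$, the right side tends to $e^{L\xi}-1$ locally uniformly. By Hurwitz's theorem, the zeros with $L\xi$ bounded consist of one zero $\xi_l$ with $L\xi_l\to2\pi il$ for each $l\in\mathbb Z$. Here $\xi_0=0$.

Take moduli in (3.3) and use $\log\Gamma(1-\xi)=\gamma_E\xi+\frac{\pi^2}{12}\xi^2+O(\xi^3)$, where $\gamma_E$ is Euler's constant. We obtain
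$$(L+\gamma_E)\operatorname{Re}\xi_l=-\frac{\pi^2}{12}\operatorname{Re}\xi_l^2+O(L^{-3}),\qquad\text{so}\qquad \operatorname{Re}\xi_l=\frac{\pi^4l^2}{3L^3}(1+o(1)).$$

Conversely, a zero with $0<\operatorname{Re}\xi\le\pi^4L^{-3}$ satisfies $|\Gamma(1-iy)|\ge1-O(L^{-2})$, where $y=\operatorname{Im}\xi$. Since $|\Gamma(1-iy)|^2=\pi y/\sinh\pi y$, we get $y=O(1/L)$. So this zero is one of the $\xi_l$. Hence $\alpha_*=s\operatorname{Re}\xi_1$ for large $p$. ∎

## 4. The linearized equation in the half-space

Throughout this section $0<\alpha<\bar\alpha$. *Admissible growth* means a bound by $C(1+|x|)^{1+\alpha}$.

### 4.1. The kernel

For $x\in\overline{\mathbb H}$ and $y\in\mathbb H$ put
$$k(x,y)=\Theta'_{x_n}(y_n)K(x-y).$$
This is the half-space kernel of [N, Section 6] multiplied by $sy_n^{s-1}$. It is homogeneous of degree $-n-1-s$ and invariant under tangential translations. Integrating first in $y_n$, we find
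$$\int_{r/2<|y-x|<r}k\,dy\le Cr^{-1-s}.\tag{4.1}$$
Directly from the formula,
$$k(x,y)\ge cr^{-n-1-s}\qquad\text{if }x_n\le r\text{ and }y\in B_r(x+3re_n).\tag{4.2}$$

We also need a bound for the drift:
$$\Big|\int_{|y-x|>r}(y-x)k\,dy\Big|\le(r+x_n)^{-s}\,\varsigma(r/x_n),\tag{4.3}$$
where $\varsigma$ is bounded and $\varsigma(0+)=0$. To prove it, put $d\nu=\Theta_1'(\tau)|\tau-1|^{-1-sp}d\tau$. For $\vartheta>0$ this measure equals
$$s(p-1)\,\omega(\vartheta)\,d\vartheta\ \text{ at }\tau=e^{-\vartheta},\qquad s(p-1)\,e^{-\vartheta}\omega(\vartheta)\,d\vartheta\ \text{ at }\tau=e^{\vartheta}.\tag{4.4}$$
Hence the integral of $\tau-1$ over $\{|\log\tau|>r\}$ vanishes. The sets $\{|\log\tau|>r\}$ and $\{|\tau-1|>r\}$ differ by intervals of length $O(r^2)$. So $D(r)=\int_{|\tau-1|>r}(\tau-1)\,d\nu=O(r^{p-sp})$.

For $x=e_n$, polar coordinates show that the integral in (4.3) is $e_n\int_{\theta_n>0}\theta_n^{sp}D(r\theta_n)\,d\theta$. Scaling and (4.1) complete the proof of (4.3).

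The kernel $k$ need not be integrable against functions of admissible growth. We therefore put
$$\tilde k(x,y)=k(x,y)-\mathbf 1_{\{|y|>1\}}(\Theta^\sharp_{x_n})'(y_n)K(y).$$
For $|y|>2|x|+1$,
$$\tilde k=(\Theta^\flat_{x_n})'(y_n)K(y)+\Theta'_{x_n}(y_n)\big(K(x-y)-K(y)\big).$$
By (2.4), the integral of $|\tilde k|$ over a dyadic shell of large radius $\rho$ is at most $C(\rho^{-1-sp^\sharp}+\rho^{-2-s})$, locally uniformly in $x$. So, for $z$ of admissible growth and $\ell$ affine, we may define
$$I[z,\ell](x)=\int_{\mathbb H}(z\,\tilde k-\ell\,k)\,dy .$$
This takes values in $[-\infty,\infty)$ whenever $z\le\ell+C|\cdot-x|^2$ near $x$. If $z$ has at most linear growth and is $C^2$ near $x$, with tangent plane $\ell$, we write $Lz(x)=\int_{\mathbb H}(z-\ell)k\,dy$.

By Scheffé's lemma, $k(x,\cdot)$ is continuous in $x$ with values in $L^1$, away from the diagonal. Together with (4.1), this gives the following semicontinuity. Suppose that $x_j\to x$, $\ell_j\to\ell$, and $z_j\to z$ weakly-$*$ with uniform admissible growth. Suppose also that $z_j\le\ell_j+C|\cdot-x_j|^2$ in a ball of fixed radius about $x_j$. Then
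$$\limsup_j I[z_j,\ell_j](x_j)\le I[z,\ell](x).\tag{4.5}$$

### 4.2. Subsolutions

Let $Z$ be upper semicontinuous, let $z\le Z$ almost everywhere, and let both have admissible growth. Let $P$ be continuous. We call $(Z,z)$ a *subsolution with source $P$* if $I[z,\ell](x)\ge P(x)$ whenever $\ell$ touches $Z$ from above at a point $x\in\mathbb H$. A continuous function $w$ is a *solution with source $P$* if $(\pm w,\pm w)$ are subsolutions with sources $\pm P$.

**Lemma 4.1.** *If $(Z_i,z_i)$ are subsolutions with sources $P_i$, $i=1,2$, then $(Z_1+Z_2,z_1+z_2)$ is a subsolution with source $P_1+P_2$. If $(Z,0)$ is a subsolution with source zero, then $Z\le0$ in $\mathbb H$.*

*Proof.* Let $\ell$ touch $Z_1+Z_2$ from above at $x_0$. Choose $\phi=\ell+C|\cdot-x_0|^2$ so that $Z_1+Z_2-\phi$ has a strict local maximum at $x_0$. Maximize
$$Z_1(x)+Z_2(y)-\phi(x)-j|x-y|^2$$
near $(x_0,x_0)$. As $j\to\infty$, the maximum points satisfy $x,y\to x_0$, $j|x-y|^2\to0$ and $Z_1(x)+Z_2(y)\to\ell(x_0)$.

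Cutting $z_i$ off outside a large ball, and replacing $\tilde k$ by $k$, changes $I$ by a continuous function of the base point. We absorb this function into $P_i$. In the two inequalities, write the variable of integration as $x+x_n\eta$ and $y+y_n\eta$, and add. This gives
$$\int F_j(\eta)\,k(e_n,e_n+\eta)\,d\eta\ge x_n^{1+s}P_1(x)+y_n^{1+s}P_2(y),$$
where
$$F_j=z_1(x+x_n\eta)+z_2(y+y_n\eta)-Z_1(x)-Z_2(y)-x_n\nabla\phi(x)\cdot\eta-2j(x_n-y_n)(x-y)\cdot\eta .$$

Maximality gives $F_j\le(C+j|x-y|^2)|\eta|^2$ for small $\eta$. Moreover $|F_j|\le C(1+|\eta|)$, and $F_j\to(z_1+z_2-\ell)(x_0+x_{0,n}\eta)$ in $L^1_{\rm loc}$. Passing to the limit as in (4.5) proves the first assertion.

For the second, we have $\int\ell k\,dy\le0$ at every contact point $x$. By (4.3), this forces $Z(x)=\ell(x)\le0$. Every point $x_0$ is a limit of contact points at which $Z\ge Z(x_0)$. ∎

### 4.3. A Liouville theorem

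For smooth bounded $G$ put
$$\mathcal LG(\theta)=\int_0^\infty\Big[G(\theta+\vartheta)-G(\theta)+e^{-\vartheta}\big(G(\theta-\vartheta)-G(\theta)\big)\Big]\omega(\vartheta)\,d\vartheta .$$
The integral also converges for $G=e^{\zeta\theta}$ when $-1-s<\operatorname{Re}\zeta<s$, and then $\mathcal LG=\Phi(\zeta)G$ by (3.1). If $g(x_n)=x_nG(\log x_n)$, then integration in $y'$ and (4.4) give
$$Lg=c\,x_n^{-s}(\mathcal LG)(\log x_n),\qquad c=c(n,s,p)>0.\tag{4.6}$$

Let
$$\mathcal S=\prod_{i=0}^N\big(\partial_\theta-(i+1)s\big)\,\mathcal L .$$
This is a convolution operator. Its kernel is a compactly supported distribution plus a smooth function. By (3.2), the coefficient of $G(\theta+\vartheta)$ is $O(e^{-\Lambda\vartheta})$ as $\vartheta\to\infty$, and that of $G(\theta-\vartheta)$ is $O(e^{-(1+s)\vartheta})$. Hence $\mathcal Se^{\zeta\theta}=\Psi(\zeta)e^{\zeta\theta}$ throughout the strip of Lemma 3.1.

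**Theorem 4.2.** *Let $w\in C(\overline{\mathbb H})$ vanish on $\partial\mathbb H$ and be a solution with source $P(x_n)$, where $P\in\mathcal P$. Then*
$$w=bx_n+\sum_\zeta\pi_\zeta(\log x_n)\,x_n^{1+\zeta}.$$
*The sum is over the zeros of $\Phi$ with $0<\operatorname{Re}\zeta\le\alpha$, and $\pi_\zeta$ is a polynomial of degree less than the multiplicity of $\zeta$.*

*Proof.* *Step 1: smoothing.* Let $\lambda>0$ and $e\in\mathbb R^{n-1}$. The function $w(\lambda x+e)$ satisfies the same hypotheses, with a source depending continuously on $(\lambda,e)$. Indeed, replacing $\mathbf 1_{\{|y|>1\}}K(y)$ by $\mathbf 1_{\{|y-e|>\lambda\}}K(y-e)$ in $\tilde k$ changes $I$ by an element of $\mathcal P$.

By Lemma 4.1, (4.5) and Riemann sums, the hypotheses also hold for every average
$$W(x)=\int w(\lambda x+e)\,\eta(\lambda,e)\,d\lambda\,de,\qquad\eta\in C_0^\infty .$$
Such a function is smooth in $\mathbb H$, so it satisfies the equation pointwise. Its tangential derivatives and $x\cdot\nabla W$ are again averages. The asserted functions form a finite-dimensional space, so it suffices to prove the theorem for $W$.

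*Step 2: one-dimensional solutions.* Suppose that $W=x_nG(\log x_n)$. Then $G$ and all its derivatives are $O(e^{-\theta}+e^{\alpha\theta})$.

Cut $W$ off smoothly at a large height. By (4.6) and the equation, $\mathcal L$ of the truncated $G$ is a combination of the functions $e^{(i+1)s\theta}$, $i\le N$, plus an error. The error tends to zero locally uniformly as the height tends to infinity. Hence $\mathcal SG=0$.

Write $G=G_-+G_+$ smoothly, with $G_-$ supported in $\{\theta<1\}$ and $G_+$ in $\{\theta>0\}$. Put $H=\mathcal SG_+=-\mathcal SG_-$. The first expression shows that $H$ and its derivatives are $O(e^{\Lambda\theta})$ at $-\infty$. The second shows that they are $O(e^{-(1+s)\theta})$ at $+\infty$.

Thus $\hat H(\zeta)=\int e^{-\zeta\theta}H\,d\theta$ is holomorphic in the strip of Lemma 3.1 and decays rapidly along vertical lines. For small $\delta>0$,
$$\hat G_+=\hat H/\Psi\ \text{ on }\operatorname{Re}\zeta=\alpha+\delta,\qquad \hat G_-=-\hat H/\Psi\ \text{ on }\operatorname{Re}\zeta=-1-\delta .$$
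By inversion and Lemma 3.1, $G$ is the sum of the residues of $e^{\zeta\theta}\hat H/\Psi$ between these lines. The residue at $-1$ vanishes because $W=0$ on $\partial\mathbb H$. This is the asserted form.

*Step 3: tangential derivatives.* Suppose that $|W|\le C(1+|x|)^\kappa$ with $0\le\kappa\le1+\alpha$, and let $Z=\partial_iW$ with $i<n$. We claim that
$$|Z|\le CR^{\kappa-1}\quad\text{in }\mathbb H\cap B_R,\qquad R\ge1.\tag{4.7}$$

Let $\Pi=1+|x|^2/R^2$. If $\lambda=\sup Z/\Pi$ is positive, it is attained at some $x\in\mathbb H$. Put $\rho=R+|x|$ and $r=\delta\rho$. Use a smooth radial cutoff to write $k=k_1+k_2$, with $k_1$ supported in $|y-x|\le2r$ and $k_2$ in $|y-x|\ge r$. By (4.2),
$$\mathfrak m=\int k_2\,dy\ge c(r+x_n)^{-1-s}.$$

Differentiate the equation for $W$ in $x_i$. The source and the term subtracted in $\tilde k$ do not depend on $x_i$. Using $Z\le\lambda\Pi$, with equality at $x$, we obtain
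$$\lambda\Pi(x)\mathfrak m\le\frac{\lambda}{R^2}\int|y-x|^2k_1\,dy+\lambda|\nabla\Pi(x)|\,\Big|\int(y-x)k_2\,dy\Big|+\Big|\int W\partial_{x_i}k_2\,dy\Big| .$$

We have $\Pi(x)\asymp\rho^2/R^2$. By (4.1), the first term on the right is at most $C\delta^{1-s}$ times the left side. By (4.3), the second is at most $C\rho^{-1}(r+x_n)\sup_{[r,2r]}\varsigma(\cdot/x_n)$ times the left side. This factor is uniformly small for small $\delta$, as one sees by treating $x_n\le\sqrt\delta\rho$ and $x_n>\sqrt\delta\rho$ separately.

Fix $\delta$ so that both terms can be absorbed. The last term is at most $C\rho^{\kappa-2-s}$. Hence $\lambda\le CR^{\kappa-1}$. The same argument applies to $-W$, and (4.7) follows.

Apply (4.7) to $W$ with $\kappa=1+\alpha$, and then to $\partial_iW$ with $\kappa=\alpha<1$. It follows that $\partial_iW$ depends only on $x_n$ and grows sublinearly. By Step 2 it vanishes. Step 2 therefore applies to $W$. ∎

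## 5. Approximation and the estimate at boundary points

**Proposition 5.1.** *Let $0<\alpha<\bar\alpha$, $\varepsilon_j\to0$ and $R_j\to\infty$, where $R_j=\infty$ is allowed. Let $\Omega_j=\{x_n>\gamma_j(x')\}$, with $\gamma_j/\varepsilon_j\to0$ locally uniformly. Suppose that, for each $R$ and all large $j$, $u_j$ is a positive solution in $\Omega_j\cap B_R$ with right side $f_j$.*

*Assume that in $B_{R_j}$*
$$U_j=(x_n+\varepsilon_jw_j)_+,\qquad|w_j|\le M(1+|x|)^{1+\alpha},\qquad\varepsilon_j|w_j|\le M(1+|x|),\tag{5.1}$$
*with $U_j=x_n+\varepsilon_jw_j$ on $\overline\Omega_j$. Assume also that, locally uniformly in $x$ and $t\ge0$,*
$$f_j(x)+\int_{|y|>R_j}[\Theta_t(U_j)-\Theta_t(y_n)]K(x-y)\,dy=Q_j(t)+\varepsilon_jF(t)+o(\varepsilon_j),\tag{5.2}$$
*where $Q_j\in\mathcal P$ and $F$ is continuous.*

*Then a subsequence of $w_j|_{\overline\Omega_j}$ converges locally uniformly to some $w\in C(\overline{\mathbb H})$. The limit vanishes on $\partial\mathbb H$ and is a solution with source $P(x_n)-F(x_n)$ for some $P\in\mathcal P$.*

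*Proof.* Define $P_j\in\mathcal P$ by
$$-\varepsilon_jP_j(t)=Q_j(t)+\int_{1<|y|<R_j}[\Theta^\sharp_t(U_j)-\Theta^\sharp_t(y_n)]K(y)\,dy .$$
Pass to a subsequence so that $w_j\to w$ weakly-$*$. We may also assume that either $P_j$ converges, or $\|P_j\|\to\infty$ and $P_j/\|P_j\|$ converges.

For $x\in\overline{\mathbb H}$, let $\overline w(x)$ and $\underline w(x)$ be the upper and lower limits of $w_j(y)$ as $j\to\infty$ and $\overline\Omega_j\ni y\to x$. Then $\underline w\le w\le\overline w$ almost everywhere.

*Step 1: contact points.* Let $\ell$ touch $\overline w$ from above at $x\in\overline{\mathbb H}$, and suppose that $x_n>0$ or $\overline w(x)>0$. Along a subsequence there are points $x_j\to x$ and affine functions $\ell_j\to\ell$ such that $\ell_j(x_j)=w_j(x_j)$ and
$$w_j\le\ell_j+C|\cdot-x_j|^2\quad\text{on }\overline\Omega_j\cap B_\delta(x_j).$$
Since $w_j=o(1)$ on $\partial\Omega_j$, we have $x_j\in\Omega_j$. Moreover,
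$$U_j\le\big(y_n+\varepsilon_j\ell_j+C\varepsilon_j|y-x_j|^2\big)_+\quad\text{in all of }B_\delta(x_j).$$
For contact from below, the corresponding inequality holds in $B_{\delta/2}(x_j)$. Indeed, the lower barrier is increasing in $y_n$ and is nonpositive on $\partial\Omega_j$.

Apply Lemma 2.3 with the affine function $y_n+\varepsilon_j\ell_j$ and $t=t_j=U_j(x_j)$, and divide by $\varepsilon_j$. Fix a small $r$ and a large $T$, and consider the following regions.

- On $B_r(x_j)$ the integral is at most $Cr^{1-s}$, by (2.2).
- On $B_T\setminus B_r(x_j)$ it converges to the integral of $(w-\ell)k$, by Lemma 2.2.
- On $\{|y|>T\}$, replacing $y_n+\varepsilon_j\ell_j$ by $y_n$ costs at most $CT^{-s}$.
- On $\{T<|y|<R_j\}$, we then replace $K(x_j-y)$ by $K(y)$ and $\Theta_t$ by $\Theta^\sharp_t$. By Lemma 2.1 and (2.4), a dyadic shell of radius $\rho$ costs at most $C(\rho^{\alpha-1-s}+\rho^{\alpha-sp^\sharp})$.
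- On $\{|y|>R_j\}$ we use (5.2).

The integral left over from the fourth region is the one in the definition of $P_j$, minus its part over $\{1<|y|<T\}$. By Lemma 2.2, that part converges to the corresponding part of the term subtracted in $\tilde k$. Letting $j\to\infty$, then $r\to0$ and $T\to\infty$, we obtain
$$I[w,\ell](x)\ge\limsup_jP_j(t_j)-F(x_n).\tag{5.3}$$
The symmetric inequality holds for $\underline w$.

*Step 2: the source.* Suppose that $\|P_j\|\to\infty$. The limit of $P_j/\|P_j\|$ is positive or negative on some interval. Contact points are dense, so we can choose one with $x_n$ in that interval. This contradicts (5.3) or its counterpart. Hence $P_j\to P\in\mathcal P$.

Thus $(\overline w,w)$ and $(-\underline w,-w)$ are subsolutions with opposite sources. By Lemma 4.1, $\overline w=\underline w$ in $\mathbb H$.

*Step 3: boundary values.* Suppose that $\overline w(x_0)>0$ for some $x_0\in\partial\mathbb H$. Maximize $\overline w-A|x-x_0|^2-\lambda x_n$ over $\overline{\mathbb H}\cap\overline B_1(x_0)$. For a fixed large $A$, the maximum point $x$ lies in $B_{1/2}(x_0)$ and satisfies $\overline w(x)>0$ and $\lambda x_n\le C$.

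The tangent plane satisfies $\ell\ge\lambda y_n-C(1+|y|)$, and $w-\ell\le A|y-x|^2$ in $B_{1/2}(x)$. By (4.1) and (4.2), $I[w,\ell](x)\le C-c\lambda$. For large $\lambda$ this contradicts (5.3).

Hence $\overline w\le0$ on $\partial\mathbb H$, and likewise $\underline w\ge0$. So $\overline w=\underline w$ on $\overline{\mathbb H}$, which gives the uniform convergence. ∎

*Proof of Theorem 1.4, part 1.* Assume (2.5). For $r\le1/2$ put
$$e(r)=\min_{b\in\mathbb R}\ r^{-1}\sup_{\overline\Omega\cap B_r}|U-bx_n|,$$
and let $b(r)$ be a minimizer. Then $e\le C$, and $e(r)\to0$ uniformly by Lemma 2.5. Evaluation at $re_n/2$ gives
$$|b(r)-b(2r)|\le C(e(r)+e(2r)),$$
and $b(r)\asymp1$ for small $r$.

We claim that $e(r)\le Cr^\alpha$. Otherwise there are solutions and radii $r_j$ such that
$$e(r_j)r_j^{-\alpha}\to\infty,\qquad e(r)r^{-\alpha}\le2e(r_j)r_j^{-\alpha}\quad(r_j\le r\le1/2).$$
Necessarily $r_j\to0$. Put $b_j=b(r_j)$ and
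$$U_j(x)=\frac{U(r_jx)}{b_jr_j},\qquad\varepsilon_j=\frac{e(r_j)}{b_j},\qquad R_j=\frac1{2r_j}.$$
Then $\varepsilon_j\to0$ and $r_j^\alpha=o(\varepsilon_j)$. The rescaled boundaries satisfy $|\gamma_j|\le r_j|x'|^2$. Summing the increments of $b$ gives (5.1) on $\overline\Omega_j$. Elsewhere we take $w_j=-(x_n)_+/\varepsilon_j$.

We check (5.2) with $F=0$. The rescaled right side $b_j^{-s(p-1)}r_j^sf(r_jx)$ is a constant plus $O(r_j^\alpha)$. By (1.3),
$$\int_{|y|>R_j}\big(u_j^{p-1}+|y|^{s(p-1)}\big)K\,dy\le Cr_j^s.$$
So replacing $K(x-y)$ by $K(y)$ costs $O(r_j^{1+s})$. By (2.4), replacing $\Theta_t$ by $\Theta_t^\sharp$ then costs $O(r_j^{sp^\sharp})$. What remains belongs to $\mathcal P$.

Since $\alpha<\alpha_*$, Proposition 5.1 and Theorem 4.2 show that a subsequence of $w_j$ converges uniformly on $\overline\Omega_j\cap B_1$ to a multiple of $x_n$. Hence $e(r_j)=o(\varepsilon_j)$, a contradiction. The claim is proved.

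Thus $b(r)$ converges as $r\to0$. Returning to the original coordinates, let $\nu_z$ be the inner normal at $z\in\partial\Omega\cap B_{3/4}$. We obtain $b_z\asymp1$ such that
$$|U(x)-b_z\,\nu_z\cdot(x-z)|\le C|x-z|^{1+\alpha}\qquad(x\in\overline\Omega\cap B_1).\tag{5.4}$$
Evaluating at $z+|z-z'|\nu_z$ gives $|b_z-b_{z'}|\le C|z-z'|^\alpha$. If $z$ is the boundary point nearest to $x$, then (5.4) gives $|U(x)/d(x)-b_z|\le Cd(x)^\alpha$. These two estimates prove part 1, with $q(z)=b_z^s$. ∎

## 6. Gradient estimates up to the boundary

It remains to continue (5.4) to radii below the distance from the boundary. Put
$$\sigma=2-p(1-s),\qquad k_0(z)=|z_n|^{p-2}|z|^{-n-sp}.$$
When $\sigma>0$, let
$$L_0w(x)=\mathrm{PV}\!\int(w(y)-w(x))k_0(x-y)\,dy.$$
Inequalities for $L_0$ are understood at contact points, as in Section 4.2. Lemma 4.1 holds for $L_0$ with the same proof, using the variables $x+\eta$ and $y+\eta$.

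**Lemma 6.1.** *Let $\sigma>0$ and $\alpha<\bar\alpha$, and let $w\in C(\mathbb R^n)$ have admissible growth. Suppose that there are polynomials $Q_T$ of bounded degree such that, for each $R$,*
$$|L_0(w\mathbf 1_{B_T})-Q_T|\le o(1)\quad\text{in }B_R\quad\text{as }T\to\infty.$$
*Then $w$ is affine.*

*Proof.* Let $W$ be a mollification of $w$. Let $Z=\partial^\beta W$, where $|\beta|$ exceeds the degrees of the $Q_T$ by at least three.

Write $k_0=k_1+k_2$ using a smooth even cutoff, with $k_1$ supported in $\{|z_n|\le2r\}$ and $k_2$ in $\{|z_n|\ge r\}$. If $p=2$, use $|z|$ in place of $|z_n|$. Let $L_1$ be the operator with kernel $k_1$.

If $p\ne2$, then $\alpha<sp$. Indeed, for even $p\ge4$ the condition $\sigma>0$ gives $sp>2$. Hence we may mollify and differentiate the equation and let $T\to\infty$. We obtain
$$L_1Z(x)-Z(x)\int k_2+\int W(y)\,\partial^\beta k_2(x-y)\,dy=0 .$$

Choose $\kappa\in(1+\alpha,2)$, with $\kappa<1+sp$ if $p\ne2$, and let $\Pi=(R^2+|x|^2)^{\kappa/2}$. Suppose that $\lambda=\sup Z/\Pi>0$ is attained at $x$, and take $r=\delta\rho$ with $\rho=R+|x|$.

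By scaling and dominated convergence, $L_1\Pi(x)\le o(1)\rho^{\kappa-\sigma}$ as $\delta\to0$, while $\int k_2\ge c\rho^{-\sigma}$. For a fixed small $\delta$ we get $\lambda\rho^{\kappa-\sigma}\le C\rho^{1+\alpha-\sigma-|\beta|}$. Thus $Z\le CR^{1+\alpha-|\beta|}$ in $B_R$, and the same holds for $-Z$.

Letting $R\to\infty$ shows that $W$ is a polynomial. Its growth forces it to be affine. ∎

*Proof of Theorem 1.4, part 2.* For $x_0\in\overline\Omega\cap B_{1/8}$ put
$$\operatorname{ex}(\rho)=\min_{\ell\text{ affine}}\ \sup_{\overline\Omega\cap B_\rho(x_0)}|U-\ell| .$$
By Campanato's criterion, it suffices to find $S$ and $d_0$ such that $\operatorname{ex}(\rho)\le S\rho^{1+\alpha}$ for all dyadic $\rho\le1/8$ whenever $d=d(x_0)\le d_0$. By (5.4), this holds with $S=C$ for $\rho\ge d$.

*Step 1: normalization.* Suppose that the estimate fails for $S=j$ at a point with $d\le e^{-j}$, for every $j$. We suppress the index $j$. Let $r$ be the largest dyadic radius at which it fails, and put $E=jr^{1+\alpha}$. Then $r/d\to0$ and $E/r\to0$.

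Let $\ell$ be optimal at radius $r$. Summing over dyadic radii shows that $\nabla\ell$ is within $Cjd^\alpha\to0$ of the slope in (5.4). After a rigid motion and multiplication of $U$ by a factor comparable to one, we may assume that $x_0=0$ and $\ell=t_0+y_n$, with $t_0\asymp d$. The same summation and (5.4) give, in $B_{1/8}$,
$$U=(\ell+v)_+,\qquad|v|\le C\min\{j\rho^{1+\alpha},\rho\}\ \text{ in }B_\rho\quad(\rho\ge r).$$

Put $w_j(x)=v(rx)/E$. Let $w$ be a weak-$*$ limit of $w_j$, and let $\overline w,\underline w$ be the upper and lower limits. We shall prove that $\overline w=\underline w$ is affine. This contradicts $\operatorname{ex}(r)\ge cE$.

Put $\mu(\rho)=t_0^{(s-1)(p-1)}\rho^{-\sigma}$. We have $|\tau_+^s-t^s|\le t^{s-1}|\tau-t|$. So for $t\asymp t_0$, the right side of (2.2) on a shell of radius $\rho$ may be replaced by $Ca\mu(\rho)$. Also, with the sum taken over dyadic radii,
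$$\mathfrak m:=\int_{|y|>r}\Theta'_{t_0}(\ell)K\,dy\asymp\sum_{r\le\rho\le d}\mu(\rho).$$

A contact point of $\overline w$ in $B_R$ yields points $x\in B_{Rr}$ at which an affine function $\ell+\lambda$ touches $U$ from above. Here $\lambda(x)=v(x)$ and $|\nabla\lambda|\le CE/r$. Put $t=U(x)$. By Lemma 2.3,
$$0\le f(x)+A_1+A_2-A_3,$$
where
$$\begin{aligned}
A_1&=\int_{|y-x|<r}[\Theta_t(U)-\Theta_t(\ell+\lambda)]K(x-y)\,dy,\\
A_2&=\int_{|y-x|>r}[\Theta_t(U)-\Theta_t(\ell)]K(x-y)\,dy,\\
A_3&=\int_{|y-x|>r}[\Theta_t(\ell+\lambda)-\Theta_t(\ell)]K(x-y)\,dy .
\end{aligned}$$
Constants below may depend on $R$ and on the test function.

*Step 2: the term $A_3$.* We claim that
$$A_3=v(x)\,\mathfrak m+o(E\mathfrak m).\tag{6.1}$$
First suppose that $\lambda$ is the constant $v(x)$. Then
$$A_3=\int_0^{v(x)}\int_{|z|>r}\Theta_t'(t+z_n-a)K(z)\,dz\,da.$$
The inner integral is $\mathfrak m(1+o(1))$. Indeed, it differs from $\mathfrak m$ by a shift of size $o(r)$ in the truncated kernel and by a dilation with factor $t/t_0\to1$.

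To account for the slope of $\lambda$, put $\Xi(\rho)=\int_{|z|>\rho}\Theta_t(t+z_n)K\,dz$. For slope $\xi$ the corresponding integral equals $|\xi|^{sp}\,\Xi(|\xi|r)$. By (2.1), $\Xi(0+)=0$. For $|a|\le t/2$,
$$|\Theta_t(t+a)+\Theta_t(t-a)|\le C(d^{s-1}|a|)^{p-1}|a|/d.$$
Hence $|\Xi(\rho)|+\rho|\Xi'(\rho)|\le C\mu(\rho)\rho^2/d$ for $\rho\le2r$. Changing the slope by $O(E/r)$ therefore costs $O(E\mu(r)\,r/d)$. This proves (6.1).

*Step 3: distant interactions.* Fix $T\ge4R$, and consider $f(x)$ together with the part of $A_2$ over $\{|y|>Tr\}$. Put $\theta=u(x)$ and $\theta_0=t_0^s$, so that $|\theta-\theta_0|\le Cd^{s-1}r$.

Replace $f(x)$ and $K(x-y)$ by their Taylor polynomials of degree $m$ in $x$. Then expand $\Theta_t(\tau)=J_p((\tau_+^s-\theta_0)-(\theta-\theta_0))$ by (2.3) and drop the remainder. By Lemma 2.1 and (2.4), a shell of radius $\rho\le1/8$ costs at most
$$CE\mu(r)\big[(\rho/r)^{\alpha-\sigma-m}+(\rho/r)^{\alpha-sp^\sharp}\big].$$
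Both exponents are negative. The function $f$ and the region $\{|y|>1/8\}$ cost
$$C\big(r^{m+1}+\mu(r)r^{1+sp^\sharp}\big)=o(E\mu(r)).$$
What remains is a polynomial $Q(x,\theta)$.

We next replace $\theta$ by $\ell(x)^s$, which differs from it by at most $Cd^{s-1}E$. If $N=0$, then $Q$ does not depend on $\theta$. Otherwise, Lemma 2.1 applied to $J_p^{(i)}$, $1\le i\le N$, gives
$$d^{s-1}|\partial_\theta Q|\le C\sum_{r\le\rho\le d}j\rho^\alpha\mu(\rho)+Cd^{s-1}\Big(1+j\sum_{d\le\rho\le1}\rho^{\alpha-2s}\Big)=o(\mathfrak m).$$
The last step uses $\mathfrak m\ge cd^{-1-s}$ and $d\le e^{-j}$. So this replacement costs $o(E\mathfrak m)$.

In the variable $x/t_0$, the function $Q(x,\ell(x)^s)$ lies in a fixed finite-dimensional space of functions analytic at $0$. The Taylor map of some fixed degree $m'$ is injective on that space. Since $r/t_0\to0$, such functions, rescaled to $x/r$ and normalized on $B_1$, converge along subsequences to nonzero polynomials of degree at most $m'$.

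*Step 4: passage to the limit.* Divide the inequality by $E\mathfrak m$. The remaining part of $A_2$, over $B_{Tr}$, is $O(E\mu(r))$ for fixed $T$, and $A_1\le CE\mu(r)$. As in Step 2 of Proposition 5.1, contact from above and below shows that $Q(x,\ell(x)^s)/(E\mathfrak m)$ stays bounded on $B_r$. After rescaling and passing to a subsequence, it converges to a polynomial $Q_T$ of degree at most $m'$.

If $\sigma\le0$, then $\mu(r)/\mathfrak m\to0$. By (6.1), $\overline w\le Q_T$ at all upper contact points in $B_R$, hence throughout $B_R$. Likewise $\underline w\ge Q_T$. So $\overline w=\underline w$ is a polynomial of admissible growth, and is therefore affine.

If $\sigma>0$, then $\mathfrak m/\mu(r)\to c_0\int_{|z|>1}k_0$, where $c_0=(p-1)s^{p-1}$. The functions $(st_0^{s-1}r)^{1-p}\Theta_t(t+r\,\cdot)$ converge to $J_p$ in the sense of Lemma 2.2. After multiplying $Q_T$ by a constant, we obtain at upper contact points of $\overline w$ in $B_R$
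$$L_0(w\mathbf 1_{B_T})\ge Q_T-C_RT^{-\eta}$$
for some $\eta>0$. The symmetric inequality holds for $\underline w$.

A diagonal argument gives these inequalities for all integers $T\ge4R$. Adding them by Lemma 4.1 and letting $T\to\infty$, we get $\overline w=\underline w$. Lemma 6.1 shows that this function is affine. ∎

*Proof of Theorem 1.1.* By Lemma 2.4, a rescaling of $u$ satisfies (1.3). Theorem 1.4 then gives $U\in C^{1,\alpha}$. The nearest boundary point $z(x)$ and the normal $\nu_{z(x)}$ are Lipschitz near the boundary, and
$$\frac{U(x)}{d(x)}=\int_0^1\nabla U\big(z(x)+\theta(x-z(x))\big)\cdot\nu_{z(x)}\,d\theta .$$
Hence $U/d$ is of class $C^\alpha$, and it is bounded below. The same holds for $v$, and the theorem follows. ∎

## 7. Optimality of the exponent

We now prove Theorem 1.2. A solution in one variable is a solution in every dimension, by Fubini's theorem. So we take $n=1$.

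We use the following standard facts [KKP]. Let exterior data have finite tail, and be continuous and of class $W^{s,p}$ in a neighborhood of $[0,1]$. Then there is a weak solution of $\mathcal Fu=0$ in $(0,1)$ with these data. It is continuous up to the endpoints, and it obeys the comparison principle.

It suffices to treat $\alpha$ slightly larger than $\alpha_*$. Since $\alpha_*<1$, either $\alpha_*$ is the real part of a zero of $\Phi$ and $\alpha_*<\bar\alpha$, or $\alpha_*=sp$ and $p$ is not an even integer.

### 7.1. A zero of the symbol

Let $\Phi(\zeta)=0$ with $\operatorname{Re}\zeta=\alpha_*$. Choose $\alpha\in(\alpha_*,\bar\alpha)$ so that no zero has real part $\alpha$. Put $g(t)=\operatorname{Re}t^{1+\zeta}$.

*Step 1: approximate linear solutions.* Let $\varphi$ be smooth on $(0,\infty)$, equal to $t^{1+\zeta}$ on $(0,2)$, and zero for large $t$. Put $G(\theta)=e^{-\theta}\varphi(e^\theta)$. Since $\Psi(\zeta)=0$, we have $\mathcal SG=O(e^{\Lambda\theta})$ as $\theta\to-\infty$.

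Fix $\Lambda'$ with $\max\{s,\alpha\}<\Lambda'<\Lambda$. Solving the ordinary differential equation for $\mathcal LG$ gives
$$\mathcal LG=\sum_i\lambda_ie^{(i+1)s\theta}+O(e^{\Lambda'\theta}),$$
where the sum is over those $i\le N$ with $(i+1)s<\Lambda'$.

By (3.2), adding to $\varphi$ a function $\psi\in C_0^\infty(3,4)$ changes $\lambda_i$ by $b_i\int\psi\,\tau^{-2-(i+1)s}d\tau$. These moments can be prescribed arbitrarily, so we may arrange that all $\lambda_i$ vanish. Then $L\varphi(t)=O(t^{\Lambda'-s})$ as $t\downarrow 0$, by (4.6).

For large $T$ put $\varphi_T(t)=\operatorname{Re}\big(T^{1+\zeta}\varphi(t/T)\big)$. Then
$$\varphi_T=g\ \text{ on }(0,2),\qquad|\varphi_T|\le Ct^{1+\alpha_*},\qquad\sup_{(0,1]}|L\varphi_T|\le CT^{\alpha_*-\Lambda'}\to0 .$$

*Step 2: nonlinear solutions.* Let $u$ solve the equation in $(0,1)$, with $U=0$ on $(-\infty,0]$ and $U=t+\varepsilon\varphi_T$ on $[1,\infty)$. For $t\geq 0$ write $U=t+\varepsilon w$. Comparison with multiples of $t_+^s$ gives $|w|\le C_Tt$.

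The concave function $\psi=t/(1+t)$ satisfies $L\psi\le-c$ on $(0,1]$, by (4.2). Fix $\eta$ with $c\eta>\sup_{(0,1]}|L\varphi_T|$.

Suppose that $\max(w-\varphi_T-\eta\psi)\ge\eta$ along a sequence $\varepsilon\to0$. The maximum points lie in $(0,1)$ and stay away from $0$. By Lemmas 2.1–2.3, their limit satisfies $L\varphi_T+\eta L\psi\ge0$, a contradiction. The same argument applies from below. So $|w-\varphi_T|\le2\eta$ for small $\varepsilon$.

Choosing $T_j\to\infty$ and then $\varepsilon_j$ small, we obtain solutions $U_j=t+\varepsilon_jw_j$ such that
$$w_j\to g\ \text{ uniformly on }[0,1],\qquad|w_j|\le Ct^{1+\alpha}\ \ (t\ge1),\qquad\sup_{t>0}|U_j/t-1|\to0 .$$

*Step 3: the contradiction.* Suppose that every $U_j$ has an expansion of the kind excluded in Theorem 1.2. Then there are $b_j$, necessarily tending to one, such that
$$S_j=\sup_{t>0}\ t^{-1-\alpha}|U_j-b_jt|<\infty .$$
If $S_j\le C\varepsilon_j$ along a subsequence, then $|g-bt|\le Ct^{1+\alpha}$ on $(0,1)$ for some $b$. This is false because $0<\operatorname{Re}\zeta<\alpha$. Hence $S_j/\varepsilon_j\to\infty$.

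For $0<r\le1$ we have $|b_j-1|\le S_jr^\alpha+C\varepsilon_j/r$. So, for each fixed $t_0>0$, the supremum over $t\ge t_0$ is $o(S_j)$. We may therefore choose $r_j\to0$ with $|U_j(r_j)-b_jr_j|\ge\frac12S_jr_j^{1+\alpha}$. Write
$$\frac{U_j(r_jt)}{b_jr_j}=t+\tilde\varepsilon_j\tilde w_j(t),\qquad\tilde\varepsilon_j=\frac{S_jr_j^\alpha}{b_j}.$$
Then $|\tilde w_j|\le t^{1+\alpha}$ and $|\tilde w_j(1)|\ge1/2$. Also $\tilde\varepsilon_j\to0$, because $U_j/t\to1$ uniformly.

Apply Proposition 5.1 with $R_j=\infty$, and then Theorem 4.2. We obtain a nonzero combination of modes, all with $\operatorname{Re}\zeta<\alpha$, that is $O(t^{1+\alpha})$ as $t\downarrow0$. No such combination exists. Hence one of the $u_j$ proves Theorem 1.2 in this case.

### 7.2. The exponent $sp$

Suppose that $sp<1$ and $p$ is not an even integer. Let $u$ solve the equation in $(0,1)$, with
$$u=1\ \text{ on }(-\infty,-1),\qquad u=0\ \text{ on }[-1,0],\qquad u=t^s\ \text{ on }[1,\infty).$$
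By comparison, $u\ge t_+^s$.

By Section 2.1, there is $\kappa>0$ such that $|(\Theta_t^\flat)'(\tau)|\le C\tau^{-1-\kappa}$ for large $\tau$, locally uniformly in $t$. Let $sp<\alpha<\min\{1,sp+\kappa\}$, and suppose that $U=bt+O(t^{1+\alpha})$ as $t\downarrow0$. Then $b\ge1$.

For $r\to0$ put $U_r(y)=U(ry)/(br)$ and $\varepsilon=r^{sp}$. For $y>0$,
$$|U_r-y|\le Cr^\alpha y^{1+\alpha},\qquad U_r\asymp y .$$
Let $R\to\infty$ so slowly that $r^\alpha R^{1+\alpha}=o(\varepsilon)$ and $R<1/r$. Then (5.1) holds, for any exponent below $\bar\alpha$, with $w_j\to0$ uniformly.

We compute the left side of (5.2) modulo $\mathcal P$. On $(R,\infty)$, replacing $K(x-y)$ by $K(y)$ and dropping $\Theta^\flat_t$ costs at most
$$Cr^\alpha\int_R^\infty\big(y^{\alpha-2-s}+y^{\alpha-1-sp-\kappa}\big)\,dy=o(\varepsilon).$$
The interval $(-1/r,-R)$ contributes nothing. On $(-\infty,-1/r)$, replacing the kernel costs $O(r^{1+s})=o(\varepsilon)$, and $\Theta^\flat_t$ contributes
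$$\frac{r^{sp}}{sp}\Big[\Theta^\flat_t\big(\tfrac1{br}\big)-\Theta_t^\flat(0)\Big]=\varepsilon\,\frac{\mathcal R_1(+\infty)-\mathcal R_1(0)}{sp}\,t^{s(p-1)}+o(\varepsilon).$$

Here $\mathcal R_1(0)=-1$. Also $\mathcal R_1(+\infty)=0$ if $p$ is not an integer, and $\mathcal R_1(+\infty)=1$ if $p$ is odd. So (5.2) holds with $F(t)=ct^{s(p-1)}$ and $c>0$.

By Proposition 5.1, the zero function is a solution with source $P-F$ for some $P\in\mathcal P$. Hence $F\in\mathcal P$, which is false because $N<p-1$. This completes the proof of Theorem 1.2. ∎

## 8. Concluding remarks and further research

We have not treated the endpoint $\alpha=\alpha_*$. When $\alpha_*=1$, we have not determined the optimal regularity beyond the Hölder scale. That would require expansions that include the curvature of the boundary and the quadratic interactions of the modes.

Theorem 1.2 shows that the exponent in the Reifenberg flat theorem of [N] cannot exceed $\alpha_*$. It is natural to ask whether every $\alpha<\alpha_*$ is attained there once the flatness constant is small enough. Our argument does not decide this, because it compares each solution with an explicit profile.

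Finally, the lower bound in (1.3) is essential to the linearization. For sign-changing solutions, the optimal exponent at boundary points where $u/d^s$ vanishes remains open.
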